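\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}
\title[Defocusing waves of infinite energy on the line]{Global well-posedness for the one dimensional defocusing wave equation with rough data or multiplicative white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing wave equation on the line, with a polynomial nonlinearity of any odd degree $p \geq 3$, is globally well-posed in $H^{s} \times H^{s-1}$ for $\frac12 - \frac1p \leq s \leq 1$. The lower bound is sharp. We also prove that the equation has a unique global solution when it is driven by multiplicative space-time white noise with an arbitrary Lipschitz coefficient. Both results rest on the flux of a truncated energy through characteristics. No invariant measure is used.
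\end{abstract}
\maketitle

\section{Introduction}
This paper concerns solutions of infinite energy to the semilinear wave equation
\begin{equation}\label{nlw}
u_{tt} - u_{xx} + f(u) = 0, \qquad (u, u_{t})|_{t = 0} = (u_{0}, u_{1}), \qquad u : [0, \infty) \times \R \rightarrow \R.
\end{equation}
Throughout, $f$ is a real polynomial of odd degree $p \geq 3$ with positive leading coefficient. The model case is $f(u) = u^{p}$. There the equation is invariant under $u \mapsto \lambda^{2/(p-1)} u(\lambda t, \lambda x)$, and the critical Sobolev exponent is $\frac12 - \frac{2}{p-1}$.

Free waves on the line do not disperse, so the local theory stops before this exponent is reached. Christ, Colliander and Tao \cite{CCT} showed that the model equation is locally well-posed in $H^{s} \times H^{s-1}$ for $s \geq \frac12 - \frac1p$, which is the condition for $H^{s} \subset L^{p}$, and ill-posed for smaller $s$. When $s = 1$ the solutions are global, by conservation of
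\begin{equation}\label{energy}
E(u(t)) = \int \Big( \frac12 u_{t}^{2} + \frac12 u_{x}^{2} + F(u) \Big) dx, \qquad F' = f.
\end{equation}

For $s < 1$ the energy is in general infinite. The usual substitutes are the Fourier truncation method of Bourgain \cite{B} and the $I$-method of \cite{CKSTT}. See \cite{KT} for wave maps on the line, and \cite{KPV}, \cite{GP}, \cite{R}, \cite{D} for semilinear waves in three dimensions. For $(\ref{nlw})$, the Gibbs measure yields global solutions for almost all data of Brownian regularity \cite{MV}. To our knowledge, it has remained open whether all the local solutions of \cite{CCT} are global. We show that they are.

\begin{theorem}\label{t1}
Suppose that $f(0) = 0$. Then $(\ref{nlw})$ is globally well-posed in $H^{s}(\R) \times H^{s-1}(\R)$ for
\begin{equation}\label{range}
\frac12 - \frac1p \leq s \leq 1.
\end{equation}
\end{theorem}

Theorem $\ref{t1}$ follows from a result which requires less smoothness and nothing at spatial infinity.

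\begin{definition}\label{d1}
Write the free wave with data $(u_{0}, u_{1})$ as
\begin{equation*}
z(t,x) = a(x - t) + b(x + t), \qquad a + b = u_{0}, \qquad b' - a' = u_{1}.
\end{equation*}
Let $\Delta(t,x) = \{ (\tau, y) : 0 \leq \tau \leq t, \ |y - x| \leq t - \tau \}$ and $\D G(t,x) = \frac12 \iint_{\Delta(t,x)} G$. A solution to $(\ref{nlw})$ on $[0,T)$ is a function $u \in L^{p}_{loc}([0,T) \times \R)$ such that $u = z - \D f(u)$.
\end{definition}

\begin{theorem}\label{t2}
Suppose that $a, b \in L^{p}_{loc}(\R) \cap H^{s}_{loc}(\R)$ for some
\begin{equation}\label{sp}
s > \frac12 - \frac{1}{p-1}.
\end{equation}
Then $(\ref{nlw})$ has a unique solution on $[0, \infty)$, and $u - z$ is continuous.
\end{theorem}

\begin{remark}
Theorem $\ref{t2}$ applies, for every $p$, when $u_{0}$ has locally bounded variation and $u_{1}$ is a Radon measure. It also applies when $a$ and $b$ are locally H{\"o}lder continuous of every order less than $\frac12$, as Brownian paths are.
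\end{remark}

\begin{remark}
For any solution, $\D f(u)$ is locally bounded, so the hypothesis $z \in L^{p}_{loc}$ is necessary. If $s < \frac12 - \frac1p$, take $b = 0$ and a compactly supported $a \in H^{s} \setminus L^{p}$. Then there is no solution on any time interval. Thus the lower bound in $(\ref{range})$ is sharp.
\end{remark}

Infinite energy can also be supplied by a random force. Let $W$ be a space-time white noise, and consider
\begin{equation}\label{snlw}
u_{tt} - u_{xx} + f(u) = \sigma(u) \dot{W}.
\end{equation}
Following Walsh \cite{W}, a solution is a continuous adapted random field such that
\begin{equation}\label{mild}
u = z + \Psi - \D f(u), \qquad \Psi(t,x) = \frac12 \iint_{\Delta(t,x)} \sigma(u) \, dW.
\end{equation}
Global existence is classical when the drift and $\sigma$ are Lipschitz \cite{CN}. It persists for coefficients which exceed linear growth by suitable powers of a logarithm \cite{M}, \cite{MS}, while a superlinear drift of the focusing sign can cause explosion \cite{FN}. Defocusing polynomial drifts are treated in \cite{Ch} and \cite{O} when the noise is regular enough in $x$ for the energy to be locally finite. This excludes white noise. For additive white noise and a cubic drift on the two dimensional torus, Gubinelli, Koch, Oh and Tolomeo \cite{GKOT} proved global well-posedness by a stochastic version of the $I$-method. Our last result allows multiplicative noise and any degree.

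\begin{theorem}\label{t3}
Suppose that $\sigma : \R \rightarrow \R$ is Lipschitz, and that $a$ and $b$ are deterministic and locally H{\"o}lder continuous of some order $s$ satisfying $(\ref{sp})$. Then $(\ref{snlw})$ has a unique solution on $[0, \infty) \times \R$.
\end{theorem}

The proofs are based on the following count. Suppose that the part of $u$ at frequencies below $N$ has energy $A^{p+1}$. The energy flux then bounds the integral of $|u|^{p-1}$ along every characteristic by $A^{p-1}$. A wave of frequency $N$ feels the potential only through this integral divided by $N$. It is therefore almost free if $N \gg A^{p-1}$, and it exchanges little energy with the low frequencies. On the other hand, data in $H^{s}$ carry energy $N^{2 - 2s}$ below frequency $N$. The two requirements
\begin{equation*}
N \gg A^{p-1}, \qquad N^{2 - 2s} \ll A^{p+1}
\end{equation*}
are compatible exactly when $(\ref{sp})$ holds.

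For $\sigma$ of linear growth this count is borderline. The noise injects energy below frequency $N$ at the rate $N A^{2}$, which is already $A^{p+1}$ when $N = A^{p-1}$. We show that the waves generated by the low frequencies decay exponentially in $N / A^{p-1}$. This allows us to take $N \sim A^{p-1} \log A$, and the logarithm can be absorbed by an argument of Osgood type.

Several ingredients come from earlier work. The truncated energy is that of the $I$-method, and the induction on frequency in Lemma $\ref{ltame}$ is a simple analog of the long time Strichartz estimates of Dodson \cite{D}. The flux through characteristics is classical; see \cite{LT} and \cite{WY} for its role in the decay of finite energy solutions. Lebesgue norms in null coordinates were used for Dirac equations in \cite{MNT} and \cite{Ca}. Gronwall arguments with a logarithmic loss appear for random waves in \cite{BT} and \cite{GKOT}.

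\begin{remark}
We do not know whether $(\ref{sp})$ can be relaxed in Theorems $\ref{t2}$ and $\ref{t3}$. The proofs use the fact that a polynomial maps band limited functions to band limited functions, so they do not cover $|u|^{p-1} u$ when $p$ is not an odd integer.
\end{remark}

\section{Local result}
Fix $T \geq 1$ and let $\T = \R / 8T \mathbb{Z}$. Multiply $a$ and $b$ by a smooth function which equals one on $[-T, T]$ and is supported in $[-2T, 2T]$, and extend them periodically. Likewise, regard the restriction of $W$ to $|x| \leq 4T$ as a white noise on $[0, \infty) \times \T$. We call the result the periodic problem. It coincides with the original problem in $\Delta(T, 0)$.

\begin{theorem}\label{tloc}
Assume the hypotheses of Theorem $\ref{t2}$ or of Theorem $\ref{t3}$. In the second case the following statements hold almost surely.
\begin{enumerate}
\item Two solutions in a triangle $\Delta$ with the same free wave $z|_{\Delta}$ agree in $\Delta$.
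\item Either the periodic problem has a solution on $[0,T]$, in which case we set $T_{*} = \infty$, or it has a solution on an interval $[0, T_{*})$, $0 < T_{*} \leq T$, on which $u - z$ is unbounded. In both cases $u - z$ is continuous.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider first $(\ref{nlw})$. If $u, \tilde{u} \in L^{p}(\Delta)$ are solutions, then $u - z$ and $\tilde{u} - z$ are bounded and continuous, so
\begin{equation*}
|f(u) - f(\tilde{u})| \leq C (1 + |z|)^{p-1} |u - \tilde{u}|.
\end{equation*}
The weight $(1 + |z|)^{p-1}$ lies in $L_{t}^{\infty} L_{x}^{1}(\Delta)$. Hence $m(t) = \sup_{x} |u - \tilde{u}|(t,x)$ satisfies $m(t) \leq C \int_{0}^{t} m$, and $m = 0$.

Let $\pi_{n}(v) = \max(-n, \min(n, v))$. By the same estimate, Picard iteration solves $v = -\D f(z + \pi_{n}(v))$ uniquely in $C([0,T] \times \T)$. The solutions for $n$ and $n + 1$ agree, and $z + v$ solves $(\ref{nlw})$, until $\| v(t) \|_{L^{\infty}}$ reaches $n$. This gives (2).

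For $(\ref{snlw})$, stop two solutions at the first time that $|u| + |\tilde{u}| \geq n$ somewhere in $\Delta$. Let $m(t)$ be the supremum in $x$ of the second moment of $(u - \tilde{u})(t,x)$ on the event that this has not happened by time $t$. The It\^{o} isometry gives $m(t) \leq C_{n} \int_{0}^{t} m$, which proves (1). The equation with the Lipschitz drift $f \circ \pi_{n}$ has a unique continuous solution on $[0,T]$; see \cite{CN} and \cite[Section 3]{MS}. The proof, by Picard iteration and Kolmogorov's criterion, is the same on $\T$. These solutions are consistent until $\| u(t) \|_{L^{\infty}}$ reaches $n$, and (2) follows.
\end{proof}

The triangles $\Delta(T,0)$ exhaust the upper half plane. So to prove Theorems $\ref{t2}$ and $\ref{t3}$ it suffices to show that $T_{*} = \infty$ for each periodic problem. Lowering $s$ if necessary, we may assume for this purpose that $0 < s < \frac12$. Then $(\ref{sp})$ reads
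\begin{equation}\label{theta}
\theta := (p-1) \Big( \frac12 - s \Big) \in (0,1).
\end{equation}

\section{A global result}
In this section and the next, space-time norms are taken over $[0,t] \times \T$, where $t \leq T$ and $t < T_{*}$. Implicit constants may depend on $f$, $\sigma$, $s$, $T$ and the data, but not on $t$ or on the parameters $A$, $K$, $L$, $N$ below.

\subsection{Norms along characteristics}
The spectrum of a function means its Fourier support in $x$. Fix an even $\chi \in C_{c}^{\infty}(-2,2)$ with $\chi = 1$ on $[-1,1]$. For $K \geq 1$ let $P_{\leq K}$ be the Fourier multiplier $\chi(\xi / K)$, and let $P_{>K} = 1 - P_{\leq K}$. Denote the kernels of $P_{\leq K}$ and $\partial_{x}^{-1} P_{>K}$ on $\T$ by $\varphi_{K}$ and $\kappa_{K}$. Then $\kappa_{K}$ is the periodization of $\kappa(Kx)$, where $\kappa(x) = 1_{x > 0} - \int_{-\infty}^{x} \check{\chi}$ is rapidly decreasing and has bounded variation. Therefore, for $1 \leq q \leq \infty$,
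\begin{equation}\label{kernel}
\| \varphi_{K} \|_{L^{q}} \lesssim K^{1 - 1/q}, \qquad \| \kappa_{K} \|_{L^{q}} \lesssim K^{-1/q}, \qquad \| \kappa_{K}(\cdot + h) - \kappa_{K} \|_{L^{2}}^{2} \lesssim |h|.
\end{equation}

\begin{definition}
For $1 \leq q \leq \infty$ let
\begin{align*}
\| w \|_{X^{q}} &= \inf \{ \| h_{+} \|_{L^{q}} + \| h_{-} \|_{L^{q}} : h_{\pm} \geq 0, \ |w(\tau, x)| \leq h_{+}(x - \tau) + h_{-}(x + \tau) \}, \\
\| G \|_{Y^{q}} &= \max_{\pm} \Big\| \int_{0}^{t} |G(\tau, y \pm \tau)| \, d\tau \Big\|_{L^{q}_{y}}, \qquad \| w \|_{\cN} = \| \, |w|^{p+1} \|_{Y^{\infty}}^{1/(p+1)}, \\
[w]_{q,K} &= \| P_{>K} w \|_{X^{q}} + \| \partial_{x}^{-1} P_{>K} w_{t} \|_{X^{q}}.
\end{align*}
\end{definition}

Convolution in $x$ obeys Young's inequality in the scales $X^{q}$ and $Y^{q}$, and convolution with an $L^{1}$ kernel is bounded on $\cN$. We have $Y^{1} = L^{1}_{t,x}$ and $\| w \|_{L^{q}_{t,x}} \lesssim \| w \|_{X^{q}} \lesssim \| w \|_{L^{\infty}_{t,x}}$. Also, $[w]_{q,K'} \lesssim [w]_{q,K}$ if $K' \geq 2K$, since then $P_{>K'} = P_{>K'} P_{>K}$. By H{\"o}lder's inequality,
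\begin{equation}\label{holder}
\iint |w G| \leq \| w \|_{X^{2}} \| G \|_{Y^{2}}, \qquad \| w_{1} \cdots w_{k} \|_{Y^{\infty}} \lesssim \prod_{i = 1}^{k} \| w_{i} \|_{\cN} \quad (k \leq p + 1).
\end{equation}

\begin{lemma}\label{llin}
For $1 \leq q \leq \infty$ and $K \geq 1$,
\begin{align}
\| V w \|_{Y^{q}} &\leq \| V \|_{Y^{\infty}} \| w \|_{X^{q}}, \label{schur} \\
[z]_{q,K} &\lesssim \| P_{>K} a \|_{L^{q}} + \| P_{>K} b \|_{L^{q}}, \label{free} \\
[\D G]_{q,K} &\lesssim \| \kappa_{K} * G \|_{Y^{q}} \lesssim \min \big( K^{-1} \| G \|_{Y^{q}}, \ K^{-1/q} \| G \|_{L^{1}_{t,x}} \big). \label{duhamel}
\end{align}
\end{lemma}

\begin{proof}
For $(\ref{schur})$, consider the lines $x = y + \tau$; the other family is symmetric. The contribution of $h_{+}$ is at most $\| V \|_{Y^{\infty}} h_{+}(y)$. The contribution of $h_{-}$ is
\begin{equation*}
\int_{0}^{t} |V(\tau, y + \tau)| \, h_{-}(y + 2 \tau) \, d\tau.
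\end{equation*}
As an operator on $h_{-}$, this has norm at most $\| V \|_{Y^{\infty}}$ on $L^{\infty}$. The substitution $y' = y + 2\tau$ gives the same bound on $L^{1}$, and we interpolate.

Estimate $(\ref{free})$ is immediate. For $(\ref{duhamel})$, d'Alembert's formula gives
\begin{equation}\label{half}
\aligned
P_{>K} \D G(t,x) &= \tfrac12 \big( J^{-}(t, x + t) - J^{+}(t, x - t) \big), \\
\partial_{x}^{-1} P_{>K} \partial_{t} \D G(t,x) &= \tfrac12 \big( J^{-}(t, x + t) + J^{+}(t, x - t) \big),
\endaligned
\end{equation}
where $J^{\pm}(t,y) = \int_{0}^{t} (\kappa_{K} * G)(\tau, y \pm \tau) d\tau$. Now use $(\ref{kernel})$ and Young's inequality.
\end{proof}

\subsection{The truncated energy}
The next two lemmas will be used for both equations. Suppose that $u = Z - \D f(u)$, where $Z = z$ or $Z = z + \Psi$. Given $A, L \geq 1$, set
\begin{equation*}
N = L A^{p-1}, \qquad N_{i} = \frac{N}{4 (2p)^{i}}, \qquad U = P_{\leq N} u, \qquad r = P_{>N} u.
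\end{equation*}
We always take $A$ so large that the finitely many $N_{i}$ which occur are at least one. Choose the constant in the antiderivative $F$ so that $F(u) \sim (1 + |u|)^{p+1}$, take the integral in $(\ref{energy})$ over $\T$, and define
\begin{equation*}
\cE(t) = \sup_{\tau \leq t} E(U(\tau)) + \| F(U) \|_{Y^{\infty}}.
\end{equation*}
Both $U$ and $U_{t}$ are trigonometric polynomials in $x$ whose coefficients are continuous in time, so $\cE$ is continuous. The bootstrap hypothesis is
\begin{equation}\label{H}
\cE(t) \leq A^{p+1}, \qquad \| r \|_{L^{p}_{t,x}}^{p} \leq A^{1/2}.
\end{equation}

We record some consequences. Let $1 \leq K \leq N/2$, $w = P_{\leq K} u = P_{\leq K} U$, and $V = 1 + |U| + |w|$. Then $\| V \|_{\cN} \lesssim A$. Moreover $U - w = P_{\leq N} P_{>K} u$ and $r = P_{>N} P_{>K} u$. Hence
\begin{equation}\label{V}
\| V^{k} \|_{Y^{\infty}} \lesssim A^{k} \quad (k \leq p), \qquad \| U - w \|_{X^{q}} + \| r \|_{X^{q}} \lesssim \| P_{>K} u \|_{X^{q}}.
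\end{equation}
By Taylor's formula,
\begin{align}
|f(U) - f(w)| &\lesssim V^{p-1} |U - w|, \label{T1} \\
|f(u) - f(U)| &\lesssim V^{p-1} |r| + |r|^{p}, \label{T2} \\
|f(u) - f(U) - f'(w) r| &\lesssim V^{p-2} (|U - w| + |r|) |r| + |r|^{p}. \label{T3}
\end{align}
When using $(\ref{T2})$, we split $f(u) - f(U)$ into two functions, each bounded by one of the terms on the right.

The first lemma says that the high frequencies are almost free when $L$ is large.

\begin{lemma}\label{ltame}
Assume $(\ref{H})$. For $q \in \{ 2, p \}$ and every integer $k \geq 1$,
\begin{equation}\label{tame}
[u]_{q, N_{1}} \lesssim_{k} [Z]_{q, N_{k}} + N^{-1/q} A^{1/2} + L^{-k} \| P_{>N_{k+1}} u \|_{X^{q}}.
\end{equation}
\end{lemma}

\begin{proof}
Let $1 \leq i \leq k$ and take $K = N_{i+1}$ above. The spectrum of $f(w)$ lies in $|\xi| \leq 2pK = N_{i}$, so
\begin{equation*}
[\D f(u)]_{q, N_{i}} = [\D (f(u) - f(w))]_{q, N_{i}}.
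\end{equation*}
Apply $(\ref{T1})$, $(\ref{T2})$ and $(\ref{duhamel})$. We place $|r|^{p}$ in $L^{1}_{t,x}$, and the other terms in $Y^{q}$ by means of $(\ref{schur})$ and $(\ref{V})$. This gives
\begin{equation*}
[u]_{q, N_{i}} \lesssim [Z]_{q, N_{i}} + N_{i}^{-1/q} A^{1/2} + \frac{A^{p-1}}{N_{i}} \| P_{>N_{i+1}} u \|_{X^{q}}.
\end{equation*}
Since $A^{p-1} / N_{i} \lesssim_{k} L^{-1}$, combining these $k$ inequalities proves $(\ref{tame})$.
\end{proof}

Next, let
\begin{equation*}
G = f(U) - P_{\leq N} f(u), \qquad \Gamma_{y} = \{ (\tau, x) : 0 \leq \tau \leq t, \ y + \tau < x < y + 8T - \tau \}.
\end{equation*}
Thus $\Gamma_{y}$ is the exterior of the forward light cone from $(0,y)$. In the absence of noise, $U_{tt} - U_{xx} + f(U) = G$. Let $e$ be the energy density of $U$. Integrating $\partial_{t} e - \partial_{x}(U_{t} U_{x}) = U_{t} G$ over $\Gamma_{y}$,
\begin{equation}\label{flux}
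\aligned
\int_{y + t}^{y + 8T - t} e(t,x) \, dx + \sum_{\pm} \int_{0}^{t} \Big( \frac12 (U_{t} \pm U_{x})^{2} + F(U) \Big)(\tau, y \pm \tau) \, d\tau \\
= E(U(0)) + \iint_{\Gamma_{y}} U_{t} G.
\endaligned
\end{equation}
The regions $\Gamma_{0}$ and $\Gamma_{4T}$ cover $[0,t] \times \T$. So $\cE(t)$ is at most three times the supremum of the right hand side of $(\ref{flux})$ over all $y$ and all times up to $t$.

\begin{lemma}\label{lenergy}
Assume $(\ref{H})$, and suppose that $[u]_{2, N_{1}} \leq \mu A N^{-1/2}$ for some $\mu \leq 1$. Then for every $y$,
\begin{equation}\label{increment}
\Big| \iint_{\Gamma_{y}} U_{t} G \Big| \lesssim (\mu + L A^{-1/2}) A^{p+1}.
\end{equation}
\end{lemma}

\begin{proof}
Take $K = 4 N_{1} = N / (2p)$ and write $\alpha = \mu A N^{-1/2}$. By $(\ref{V})$, $\| U - w \|_{X^{2}} + \| r \|_{X^{2}} \lesssim \alpha$. By Bernstein's inequality,
\begin{equation}\label{bern}
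\| U_{t} \|_{L^{\infty}_{t,x}} \lesssim N^{1/2} A^{(p+1)/2} = L^{1/2} A^{p}.
\end{equation}
Split
\begin{equation}\label{split}
\iint_{\Gamma_{y}} U_{t} G = \iint 1_{\Gamma_{y}} U_{t} \, P_{\leq K} G + \iint P_{>K}(1_{\Gamma_{y}} U_{t}) \, G.
\end{equation}

In the first integral the term which is linear in $r$ drops out. Indeed, the spectrum of $f'(w) r$ lies in $|\xi| \geq N - 2(p-1)K = 2K$, so
\begin{equation*}
P_{\leq K} G = -P_{\leq K} \big( f(u) - f(U) - f'(w) r \big).
\end{equation*}
By $(\ref{T3})$, $(\ref{holder})$ and $(\ref{schur})$,
\begin{equation*}
\| P_{\leq K} G \|_{L^{1}_{t,x}} \lesssim A^{p-2} \alpha^{2} + A^{1/2} = \mu^{2} L^{-1} A + A^{1/2}.
\end{equation*}
Together with $(\ref{bern})$, this bounds the first integral by the right hand side of $(\ref{increment})$.

For the second integral, $P_{>N} f(w) = 0$, and so
\begin{equation*}
G = P_{>N} (f(U) - f(w)) - P_{\leq N} (f(u) - f(U)).
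\end{equation*}
The operator $P_{\leq N}$ maps $Y^{1}$ to $Y^{2}$ with norm $O(N^{1/2})$. Hence $(\ref{T1})$, $(\ref{T2})$ and $(\ref{schur})$ imply
\begin{equation}\label{GY}
\| G \|_{Y^{2}} \lesssim A^{p-1} \alpha + N^{1/2} A^{1/2} = N^{1/2} (\mu L^{-1} A + A^{1/2}).
\end{equation}
The product $P_{\leq N_{1}} 1_{\Gamma_{y}} \cdot P_{\leq N_{1}} U_{t}$ has spectrum in $[-K, K]$. Therefore
\begin{equation*}
P_{>K}(1_{\Gamma_{y}} U_{t}) = P_{>K} \big( 1_{\Gamma_{y}} \cdot P_{>N_{1}} U_{t} + P_{>N_{1}} 1_{\Gamma_{y}} \cdot P_{\leq N_{1}} U_{t} \big).
\end{equation*}
Here $P_{>N_{1}} U_{t} = \partial_{x} P_{\leq N} (\partial_{x}^{-1} P_{>N_{1}} u_{t})$ has $X^{2}$ norm $O(N \alpha)$. Since the boundary of $\Gamma_{y}$ consists of characteristics,
\begin{equation*}
P_{>N_{1}} 1_{\Gamma_{y}}(\tau, x) = \kappa_{N_{1}}(x - y - \tau) - \kappa_{N_{1}}(x - y + \tau),
\end{equation*}
which has $X^{2}$ norm $O(N^{-1/2})$. Using $(\ref{bern})$ again,
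\begin{equation}\label{UX}
\| P_{>K}(1_{\Gamma_{y}} U_{t}) \|_{X^{2}} \lesssim N \alpha + A^{(p+1)/2} \lesssim N^{1/2} A.
\end{equation}
The product of the bounds $(\ref{GY})$ and $(\ref{UX})$ is $(\mu + L A^{-1/2}) A^{p+1}$. By $(\ref{holder})$, this controls the second integral in $(\ref{split})$.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}
Suppose that $T_{*} \leq T$. With $\theta$ as in $(\ref{theta})$, let
\begin{equation*}
\delta = \frac{1 - \theta}{4}, \qquad L = A^{\delta},
\end{equation*}
and fix an integer $k \geq p / \delta$. Note that $N^{1/2 - s} \leq A^{\theta + \delta/2}$. Since $a, b \in H^{s} \cap L^{p}$, Bernstein's inequality gives
\begin{equation}\label{E0}
E(U(0)) \lesssim N^{2 - 2s} + N^{1/p} \lesssim A^{p - 1 + 2\theta + 2\delta} = o(A^{p+1}) \qquad \text{as } A \rightarrow \infty.
\end{equation}
In particular, for large $A$ the inequalities $(\ref{H})$ are strict at $t = 0$.

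Assume that $(\ref{H})$ holds at some $t < T_{*}$. Then $\| f(u) \|_{L^{1}_{t,x}} \lesssim A^{p}$, so by $(\ref{duhamel})$,
\begin{equation*}
\| P_{>N_{k+1}} u \|_{X^{q}} \lesssim [z]_{q, N_{k+1}} + N^{-1/q} A^{p}.
\end{equation*}
As $L^{-k} A^{p} \leq 1$, Lemma $\ref{ltame}$ improves this to
\begin{equation*}
[u]_{q, N_{1}} \lesssim [z]_{q, N_{k+1}} + N^{-1/q} A^{1/2}, \qquad q \in \{ 2, p \}.
\end{equation*}
For $q = p$, $(\ref{free})$ and $N^{1/p} \geq A^{2/3}$ give $\| r \|_{L^{p}_{t,x}} \lesssim 1$. For $q = 2$ we have $[z]_{2, N_{k+1}} \lesssim N^{-s}$, so Lemma $\ref{lenergy}$ applies at all times up to $t$ with
\begin{equation*}
\mu \lesssim A^{\theta + \delta/2 - 1} + A^{-1/2} = o(1).
\end{equation*}
Also $L A^{-1/2} \leq A^{-1/4}$. Thus $(\ref{flux})$ and $(\ref{E0})$ give $\cE(t) = o(A^{p+1})$, uniformly in $t$.

For one sufficiently large $A$, both inequalities in $(\ref{H})$ have improved by a factor of two. By continuity, $(\ref{H})$ holds for all $t < T_{*}$. Then $|u - z| \leq \| f(u) \|_{L^{1}_{t,x}} \lesssim A^{p}$ on $[0, T_{*})$, which contradicts Theorem $\ref{tloc}$. \qed

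\subsection{Proof of Theorem \ref{t1}}
We return to the line, with $s$ as in $(\ref{range})$. Let $q = p$ if $s < \frac12$, and $q = 2p$ otherwise. Then $H^{s} \subset L^{2} \cap L^{q}$. We have $L^{2} \subset H^{s-1}$, and also $L^{1} \subset H^{s-1}$ when $s < \frac12$. Since $f(0) = 0$, the map $u \mapsto f(u)$ is therefore Lipschitz on bounded sets from $L^{2} \cap L^{q}$ to $H^{s-1}$. The contraction principle gives a unique maximal solution $(u, u_{t}) \in C([0, T_{+}); H^{s} \times H^{s-1})$. It depends in a locally Lipschitz way on the data, and if $T_{+} < \infty$, then $u$ is unbounded in $L^{2} \cap L^{q}$.

Suppose that $T_{+} < \infty$. The data $(1 - \chi(x/R))(u_{0}, u_{1})$ tend to zero in $H^{s} \times H^{s-1}$ as $R \rightarrow \infty$. By continuous dependence near the zero solution, for large $R$ they generate a solution which is bounded in $H^{s}$ on $[0, T_{+}]$. By Theorem $\ref{tloc}$, this solution equals $u$ for $|x| \geq 2R + T_{+}$. For $|x| \leq 2R + T_{+}$, Theorem $\ref{t2}$ shows that $u - z$ is bounded, while $z$ is bounded in $H^{s}$ on $[0, T_{+}]$. So $u$ is bounded in $L^{2} \cap L^{q}$, a contradiction. Negative times follow by time reversal. \qed

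\section{A global result with white noise}
In the last section $L$ was a small power of $A$. For $(\ref{snlw})$ we can afford only $L \sim \log A$. The following deterministic lemma makes this choice possible. It says that, up to the error made in approximating $Z$, the solution can be approximated by trigonometric polynomials as well as an analytic function can.

\begin{lemma}\label{lanalytic}
There is a constant $C_{0} = C_{0}(f, T) \geq 2$ with the following property. Let $u = Z - \D f(u)$, with $u$ and $Z$ continuous. Suppose that $B \geq 1$, $K \geq C_{0} B^{p-1}$, $m \geq 1$ is an integer, and
\begin{equation*}
\| u \|_{\cN} \leq B, \qquad \| P_{>K/2} Z \|_{L^{\infty}_{t,x}} \leq 2^{-m} B.
\end{equation*}
Then $\| P_{>K'} u \|_{L^{\infty}_{t,x}} \lesssim 2^{-m} B$ for all $K' \geq mK$, with an absolute implicit constant.
\end{lemma}

\begin{proof}
Let $\mathcal{P}_{n}$ be the space of continuous functions on $[0,t] \times \T$ with spectrum in $[-nK, nK]$. Let $B \beta_{n}$ be the uniform distance from $u$ to $\mathcal{P}_{n}$, so that $\beta_{n}$ is nonincreasing. If $g \in \mathcal{P}_{n}$, then
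\begin{equation*}
u - P_{>K/2} Z + P_{>nK/2} \D (f(u) - g) = P_{\leq K/2} Z - \D g - P_{\leq nK/2} \D (f(u) - g) \in \mathcal{P}_{n}.
\end{equation*}
By $(\ref{duhamel})$ with $q = \infty$, it follows that
\begin{equation}\label{beta}
\beta_{n} \leq 2^{-m} + \frac{C}{KB} \| f(u) - g \|_{Y^{\infty}} \qquad \text{for all } g \in \mathcal{P}_{n}.
\end{equation}

We claim that $S_{k} = \sum_{n = 1}^{k} 2^{n} \beta_{n} \leq 3$ for $1 \leq k \leq m$. Taking $g = 0$ gives $S_{1} \leq 1 + C / C_{0} \leq 3$. Suppose that $2 \leq k \leq m$ and $S_{k-1} \leq 3$. Since $\beta_{k} \leq \beta_{k-1}$, we have the preliminary bound $S_{k} \leq 9$. For $n \leq k$ choose $w_{n} \in \mathcal{P}_{n}$ with $\| u - w_{n} \|_{L^{\infty}} \leq B (\beta_{n} + 4^{-n})$, and set
\begin{equation*}
d_{1} = w_{1}, \qquad d_{n} = w_{n} - w_{n-1} \quad (2 \leq n \leq k), \qquad d_{k+1} = u - w_{k}.
\end{equation*}
Then $u = \sum d_{n}$. Because $\| u \|_{\cN} \leq B$ and $S_{k} \leq 9$,
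\begin{equation*}
\sum_{n = 1}^{k+1} 2^{n} \| d_{n} \|_{\cN} \lesssim B,
\end{equation*}
with a constant independent of $k$.

Expand each monomial $u^{i}$ of $f(u)$ into products $d_{n_{1}} \cdots d_{n_{i}}$. For $n \leq k$, let $g_{n}$ consist of $f(0)$ and all the terms with $n_{1} + \dots + n_{i} \leq n$. None of these contains $d_{k+1}$, so $g_{n} \in \mathcal{P}_{n}$. A product occurs in $f(u) - g_{n}$ only if $n < n_{1} + \dots + n_{i}$. Summing the geometric series in $n$ and using $(\ref{holder})$,
\begin{equation*}
\sum_{n = 1}^{k} 2^{n} \| f(u) - g_{n} \|_{Y^{\infty}} \lesssim \sum_{i = 1}^{p} \Big( \sum_{n = 1}^{k+1} 2^{n} \| d_{n} \|_{\cN} \Big)^{i} \lesssim B^{p}.
\end{equation*}
Now $(\ref{beta})$ gives $S_{k} \leq 2^{k + 1 - m} + C / C_{0} \leq 3$ if $C_{0}$ is large, which proves the claim.

In particular $\beta_{m} \leq 3 \cdot 2^{-m}$. The lemma follows because $P_{>K'}$ is bounded on $L^{\infty}$ and vanishes on $\mathcal{P}_{m}$.
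\end{proof}

We also need a standard chaining estimate.

\begin{lemma}\label{lchain}
Let $M(t,y) = \int_{0}^{t} \int_{\T} H_{y} \, dW$ for $y \in \T$, where the $H_{y}$ are predictable. Suppose that for some constants $\Lambda > 0$ and $R \geq 1$, almost surely,
\begin{equation*}
\| H_{y} \|_{L^{2}([0,T] \times \T)}^{2} \leq \Lambda^{2}, \qquad \| H_{y} - H_{y'} \|_{L^{2}([0,T] \times \T)}^{2} \leq \Lambda^{2} R |y - y'|.
\end{equation*}
Then $M$ has a continuous version, and $\mathbb{E} \sup_{[0,T] \times \T} |M|^{2} \lesssim \Lambda^{2} \log(2R)$.
\end{lemma}

\begin{proof}
Let $k = 4 + \log R$. By the Burkholder--Davis--Gundy inequality, the $L^{k}(\mathbb{P})$ norms of $\sup_{t} |M(t,y)|$ and $\sup_{t} |M(t,y) - M(t,y')|$ are $O(k^{1/2} \Lambda)$ and $O(k^{1/2} \Lambda R^{1/2} |y - y'|^{1/2})$. Kolmogorov's criterion gives continuity. Approximate $y$ successively by points of the grids $8T 2^{-n} \mathbb{Z}$ with $2^{n} \geq R$. At level $n$ there are $O(2^{n})$ possible increments, so
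\begin{equation*}
\big\| \sup |M| \big\|_{L^{k}(\mathbb{P})} \lesssim k^{1/2} \Lambda \sum_{2^{n} \geq R} 2^{n/k} (R 2^{-n})^{1/2} \lesssim k^{1/2} \Lambda R^{1/k} \lesssim k^{1/2} \Lambda. \qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem $\ref{t3}$]
The quantity that we follow is
\begin{equation*}
Q(t) = \int_{0}^{t} \big( 1 + \| u(\tau) \|_{L^{2}(\T)}^{2} \big) d\tau.
\end{equation*}
Let $\eta \in (0,1]$ be a small constant, to be fixed in Step 3. Implicit constants are independent of $\eta$ and of the large integer $j$.\medskip

\emph{Step 1: stopping times.} Set $A = 2^{j}$. There is a constant $C_{1} = C_{1}(f,T) \geq 1$ such that, for any choice of $N$, the bounds $\cE(t) \leq A^{p+1}$ and $\| r \|_{L^{\infty}_{t,x}} \leq A$ imply $\| u \|_{\cN} \leq C_{1} A$. Define $B$, $K$, $N$ and $q_{j}$ by
\begin{equation*}
B = C_{1} A, \qquad K = C_{0} B^{p-1}, \qquad N_{3} = p j K, \qquad q_{j} = \eta A^{2} / j.
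\end{equation*}
Thus $K \sim A^{p-1}$ and $L \sim j$. Let $T_{j}$ be the minimum of $T$ and the first time at which one of the following occurs:
\begin{equation}\label{stop}
\cE(t) \geq A^{p+1}, \qquad \| r(t) \|_{L^{\infty}} \geq A^{1/(4p)}, \qquad Q(t) \geq q_{j}.
\end{equation}
Since $a$ and $b$ are H{\"o}lder continuous of order $s$, $(\ref{theta})$ gives
\begin{equation}\label{data}
\aligned
\| P_{>K/2} z \|_{L^{\infty}_{t,x}} &\lesssim K^{-s} \lesssim A^{\theta} K^{-1/2}, \\
[z]_{2, N_{2}} &\lesssim N^{-s} \lesssim j^{1/2} A^{\theta} N^{-1/2}, \\
E(U(0)) &\lesssim N^{2 - 2s} \lesssim j A^{p - 1 + 2\theta}.
\endaligned
\end{equation}
So for large $j$ none of the conditions $(\ref{stop})$ holds at $t = 0$. Up to time $T_{j}$, Bernstein's inequality and $p \geq 3$ give
\begin{equation}\label{sup}
\| u \|_{L^{\infty}_{t,x}}^{2} \lesssim N^{2/(p+1)} A^{2} \lesssim j A^{4p/(p+1)} \leq j A^{p}.
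\end{equation}
Hence $T_{j} < T_{*}$. At $t = T_{j}$, hypothesis $(\ref{H})$ holds and $\| u \|_{\cN} \leq B$.

Let $\gamma = \sigma(u) 1_{t \leq T_{j}}$. Since $|\sigma(u)| \lesssim 1 + |u|$, on $[0,T] \times \T$ we have
\begin{equation}\label{gamma}
\| \gamma^{2} \|_{Y^{\infty}} \lesssim A^{2}, \qquad \| \gamma \|_{L^{2}_{t,x}}^{2} \lesssim \eta A^{2} / j, \qquad \| \gamma \|_{L^{\infty}_{t,x}}^{2} \lesssim j A^{p}.
\end{equation}

\emph{Step 2: estimates for the noise.} In Steps 2 and 3, norms of $u$ and $\Psi$ are taken over $[0, T_{j}] \times \T$. For $R \geq 1$ let
\begin{equation*}
M_{R}^{\pm}(t,y) = \int_{0}^{t} \int_{\T} \kappa_{R}(y \pm \tau - x) \gamma(\tau, x) \, W(d\tau \, dx).
\end{equation*}
By the stochastic Fubini theorem, $(\ref{half})$ holds for $t \leq T_{j}$ with $\D G$, $K$, $J^{\pm}$ replaced by $\Psi$, $R$, $M_{R}^{\pm}$. For any $h \in L^{2}(\T)$,
\begin{equation*}
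\iint h(y \pm \tau - x)^{2} \gamma(\tau, x)^{2} \, dx \, d\tau \leq \| h \|_{L^{2}}^{2} \| \gamma^{2} \|_{Y^{\infty}}.
\end{equation*}
So by $(\ref{kernel})$ and $(\ref{gamma})$, Lemma $\ref{lchain}$ applies to $M_{R}^{\pm}$ with $\Lambda^{2} \sim A^{2} / R$. Taking $R = K/2$,
\begin{equation}\label{S1}
\mathbb{E} \| P_{>K/2} \Psi \|_{L^{\infty}_{t,x}}^{2} \lesssim j A^{2} K^{-1}.
\end{equation}
By Doob's inequality and the second bound in $(\ref{gamma})$,
\begin{equation}\label{S2}
\mathbb{E} [\Psi]_{2, N_{2}}^{2} \lesssim \sum_{\pm} \int_{\T} \mathbb{E} \sup_{t \leq T} |M_{N_{2}}^{\pm}(t,y)|^{2} dy \lesssim \| \kappa_{N_{2}} \|_{L^{2}}^{2} \, \mathbb{E} \| \gamma \|_{L^{2}_{t,x}}^{2} \lesssim j^{-1} A^{2} N^{-1}.
\end{equation}

The finitely many Fourier coefficients of $U$ satisfy, for $t \leq T_{j}$,
\begin{equation*}
d U_{t}(x) = (U_{xx} - f(U) + G)(x) \, dt + \int_{\T} \varphi_{N}(x - x') \gamma(t, x') \, W(dt \, dx').
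\end{equation*}
By It\^{o}'s formula, $(\ref{flux})$ holds with two more terms on the right hand side. The first is the It\^{o} correction
\begin{equation}\label{ito}
\frac12 \iint_{\Gamma_{y}} \varphi_{N}^{2} * \gamma^{2} \lesssim N \| \gamma \|_{L^{2}_{t,x}}^{2} \lesssim \eta A^{p+1}.
\end{equation}
The second is the martingale
\begin{equation*}
I(t,y) = \int_{0}^{t} \int_{\T} P_{\leq N}(1_{\Gamma_{y}} U_{t}) \, \gamma \, dW.
\end{equation*}
At each time up to $T_{j}$ we have $\| U_{t} \|_{L^{2}}^{2} \lesssim A^{p+1}$ and, by $(\ref{bern})$,
\begin{equation*}
\| (1_{\Gamma_{y}} - 1_{\Gamma_{y'}}) U_{t} \|_{L^{2}}^{2} \lesssim N A^{p+1} |y - y'|.
\end{equation*}
In view of the last bound in $(\ref{gamma})$, Lemma $\ref{lchain}$ applies with $R = N$ and $\Lambda^{2} \sim j A^{2p+1}$. Therefore
\begin{equation}\label{S3}
\mathbb{E} \sup |I|^{2} \lesssim j^{2} A^{2p+1}.
\end{equation}
By continuity, the energy identity holds almost surely for all $y$ and all $t \leq T_{j}$ at once.

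Let $\mathcal{G}_{j}$ be the event on which
\begin{equation}\label{good}
\| P_{>K/2} \Psi \|_{L^{\infty}_{t,x}} \leq j A K^{-1/2}, \qquad [\Psi]_{2, N_{2}} \leq j^{-1/4} A N^{-1/2}, \qquad \sup |I| \leq j^{-1} A^{p+1}.
\end{equation}
By $(\ref{S1})$, $(\ref{S2})$, $(\ref{S3})$ and Chebyshev's inequality,
\begin{equation}\label{prob}
\mathbb{P}(\mathcal{G}_{j}^{c}) \lesssim j^{-1} + j^{-1/2} + j^{4} 2^{-j} \lesssim j^{-1/2}.
\end{equation}

\emph{Step 3: on $\mathcal{G}_{j}$ the first two conditions in $(\ref{stop})$ do not occur.} For large $j$, $(\ref{data})$ and $(\ref{good})$ give $\| P_{>K/2} Z \|_{L^{\infty}_{t,x}} \leq 2 j K^{-1/2} B$. Let $m$ be the largest integer with $2^{-m} \geq 2 j K^{-1/2}$. For large $j$ we have $1 \leq m \leq pj$, so $N \geq N_{3} \geq mK$. By Lemma $\ref{lanalytic}$,
\begin{equation}\label{tail}
\| r \|_{L^{\infty}_{t,x}} + \| P_{>N_{3}} u \|_{L^{\infty}_{t,x}} \lesssim j A K^{-1/2} \sim j^{3/2} A N^{-1/2}.
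\end{equation}
Since $K \geq A^{2}$, this is $O(j)$, which is less than $A^{1/(4p)}$ for large $j$.

Next apply Lemma $\ref{ltame}$ with $q = k = 2$. By $(\ref{data})$, $(\ref{good})$ and $(\ref{tail})$,
\begin{equation*}
[u]_{2, N_{1}} \lesssim \big( j^{1/2} A^{\theta - 1} + j^{-1/4} + A^{-1/2} + j^{-2} j^{3/2} \big) A N^{-1/2} \lesssim j^{-1/4} A N^{-1/2}.
\end{equation*}
So Lemma $\ref{lenergy}$ applies with $\mu \sim j^{-1/4}$. Inserting $(\ref{increment})$, $(\ref{data})$, $(\ref{ito})$ and $(\ref{good})$ into the energy identity,
\begin{equation*}
\cE(T_{j}) \leq C (\eta + j^{-1/4}) A^{p+1}.
\end{equation*}
Fix $\eta$ so that $C \eta \leq \frac14$. Then there is a deterministic $j_{0} \geq 2$ such that on $\mathcal{G}_{j}$, for $j \geq j_{0}$, neither of the first two conditions in $(\ref{stop})$ holds at time $T_{j}$.\medskip

\emph{Step 4: summation in $j$.} Consider an outcome with $T_{*} \leq T$. If it lies in $\mathcal{G}_{j}$ with $j \geq j_{0}$, then $T_{j} < T_{*} \leq T$, and Step 3 forces $Q(T_{j}) = q_{j}$. On $[0, T_{j}]$,
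\begin{equation*}
Q' \lesssim 1 + \| U \|_{L^{p+1}}^{2} + \| r \|_{L^{\infty}}^{2} \lesssim A^{2}.
\end{equation*}
Hence the interval $\{ t < T_{*} : q_{j}/2 < Q(t) \leq q_{j} \}$ has length at least $c \eta / j$. These intervals are disjoint for different $j$, because $q_{j-1} \leq q_{j} / 2$. Consequently,
\begin{equation*}
\sum_{j \geq j_{0}} j^{-1} 1_{\mathcal{G}_{j}} \leq \frac{T}{c \eta} \qquad \text{on } \{ T_{*} \leq T \}.
\end{equation*}
By $(\ref{prob})$, the sum $\sum_{j \geq j_{0}} j^{-1} 1_{\mathcal{G}_{j}^{c}}$ has finite expectation, so it is finite almost surely. The two sums add up to a tail of the harmonic series. It follows that $\mathbb{P}(T_{*} \leq T) = 0$, and Theorem $\ref{t3}$ is proved.
\end{proof}

\end{document}
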